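# On the existence of entropy solutions to one-dimensional elastodynamics with non-convex stress

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the system $u_t=\sigma(v)_x$, $v_t=u_x$ has a global entropy solution for every initial datum of finite energy, provided that $\sigma$ is real analytic, has positive derivative and stiffens at large strains. The number of inflection points is arbitrary: every nonlinear polynomial with $\sigma'>0$ is allowed. The proof shows that Tartar's commutation relation has only Dirac solutions, without using the sign of $\sigma''$ at bounded strains.

The same conclusions hold for a generic smooth stress. A counterexample shows that compactness can fail for a smooth stress with five inflection points.

## 1. Introduction

We study the Cauchy problem with large data for the system

$$
u_t-\sigma(v)_x=0,\qquad v_t-u_x=0,\qquad \sigma:\mathbb R\to\mathbb R\ \text{smooth},\quad \sigma(0)=0,\quad \sigma'>0. \tag{1.1}
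$$

We write $U=(u,v)$, $f(U)=-(\sigma(v),u)$, and

$$
c=\sqrt{\sigma'},\qquad \Sigma(v)=\int_0^v\sigma,\qquad \mathcal E(U)=\frac{u^2}2+\Sigma(v).
$$

An entropy pair is a smooth solution $E=(\eta,q)$ of

$$
q_u=-\eta_v,\qquad q_v=-c^2\eta_u. \tag{1.2}
$$

The natural candidates for a solution are the limits of

$$
U^\varepsilon_t+f(U^\varepsilon)_x=\varepsilon U^\varepsilon_{xx},\qquad U^\varepsilon(0)=\varrho_\varepsilon*\big(\mathbf 1_{[-1/\varepsilon,1/\varepsilon]}U_0\big), \tag{1.3}
$$

where $\varrho_\varepsilon$ is a standard mollifier. Tartar [T1, T2] observed that the Young measure $\nu$ of such a sequence satisfies, at almost every point, the commutation relation

$$
\langle\nu,E\wedge E'\rangle=\langle\nu,E\rangle\wedge\langle\nu,E'\rangle,\qquad E\wedge E':=\eta q'-\eta'q. \tag{1.4}
$$

Existence follows if (1.4) forces $\nu$ to be a Dirac mass.

For a scalar law, inflection points of the flux are no obstacle. Tartar showed that $\nu$ lives on an interval where the flux is affine. Bianchini and Marconi [BM] described bounded entropy solutions and their weak limits for an arbitrary smooth flux: oscillations are confined to the linearly degenerate components, and a solution dissipates entropy only on countably many Lipschitz curves.

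For systems with a general flux, even existence is open. DiPerna [Di] proved it for (1.1) when $v\sigma''(v)>0$ for $v\ne0$, and Serre [Se] analyzed (1.4) for general $2\times2$ systems. Unbounded solutions were treated by Lin [Li], Shearer [Sh] and Serre and Shearer [SS]; see also [Gr, PT, DST]. To our knowledge, all large data existence results for (1.1) require that $\sigma''$ change sign at most once. Without this restriction, solutions are known for data of small total variation [BB]. The recent results on bounded solutions of $2\times2$ systems in [AMT, BMV, CFK] concern the genuinely nonlinear case.

Two things break down when there are several inflection points. The bounded invariant regions of (1.3) are lost. Moreover, the classical analysis of (1.4) shows that each side of the smallest characteristic rectangle containing $\operatorname{supp}\nu$ meets the set $\{\sigma''=0\}$, and this no longer leads to a contradiction.

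Our only assumption on the shape of $\sigma$ concerns large strains:

**(H)** $\sigma'(v)\to+\infty$ as $|v|\to\infty$, and there are $V_0,C>0$ and $\theta\in(0,1)$ such that
$$v\sigma''(v)\ge0\ \text{ for }|v|\ge V_0,\qquad \sigma'\le C(1+\Sigma)^\theta .$$

Every nonlinear polynomial with positive derivative satisfies (H). The main result is the following.

**Theorem 1.** *Let $\sigma$ be real analytic and satisfy* (H), *and let $\int\mathcal E(U_0)\,dx<\infty$. Then the solutions of* (1.3) *are global. Every sequence $\varepsilon\to0$ has a subsequence along which they converge, a.e. and in $L^p_{\rm loc}$ for $p<2$, to a weak solution $U$ of* (1.1) *with initial datum $U_0$. This solution satisfies $\int\mathcal E(U(t))\,dx\le\int\mathcal E(U_0)\,dx$ for a.e. $t$, and*

$$
\eta(U)_t+q(U)_x\le0 \tag{1.5}
$$

*for every entropy pair with $\eta$ convex and $|\eta|+|q|=o(\mathcal E)$ at infinity.*

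*If $U_0$ is also bounded, the convergence holds in $L^p_{\rm loc}$ for all $p<\infty$, and* (1.5) *holds for every convex pair of polynomial growth, in particular for the energy.*

The theorem follows from two statements about (1.4). The first is the reduction of measures with compact support. Here (H) is replaced by the weaker condition

$$
\int_0^{+\infty}c\,dv=\int_{-\infty}^0c\,dv=+\infty. \tag{1.6}
$$

**Theorem 2.** *Let $\sigma$ be real analytic, not affine, and satisfy* (1.6). *A compactly supported probability measure which satisfies* (1.4) *for all entropy pairs is a Dirac mass.*

We start from Serre's observation [Se] that entropy pairs supported in a characteristic half-plane have parallel averages, as long as the edge of the half-plane cuts through the characteristic rectangle of $\nu$. The new step is to move the edge *outside* this rectangle by analytic continuation. One then finds that the linear wave equation (1.2) produces no reflection at any frequency. In suitable variables (1.2) is a Dirac system with potential proportional to $\sigma''$. Liouville's theorem, applied to its Weyl functions, shows that the potential vanishes. This last argument is the one behind Borg-type theorems in spectral theory; see [CG].

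The second statement replaces the missing $L^\infty$ estimate and does not use analyticity. Call an entropy pair *tame* if its restriction to the line $\{v=0\}$ is bounded together with all its derivatives in $u$.

**Theorem 3.** *Let $\sigma$ satisfy* (H). *A probability measure with $\langle\nu,c\rangle<\infty$ which satisfies* (1.4) *for all tame pairs has compact support.*

Because $c\to\infty$, half-plane entropies of low frequency approximate the constant pair $(0,1)$. Through (1.4), this shows that $\langle\nu,\eta\rangle$ does not depend on the values of $\eta(u,0)$ for large $u$. Testing with suitable nonnegative entropies then gives bounds on all exponential moments of $\nu$.

Finally, we examine the role of analyticity. Fix $\sigma_*$ satisfying (H), with $v\sigma_*''>0$ for $|v|\ge V_0$. The set

$$
\mathcal S=\Big\{\sigma\in C^\infty(\mathbb R):\ \sigma(0)=0,\ \ \tfrac12\sigma_*'\le\sigma'\le2\sigma_*',\ \ v\sigma''\ge0\text{ for }|v|\ge V_0\Big\}
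$$

is closed in the Fréchet space $C^\infty(\mathbb R)$, and all its elements satisfy (H).

**Theorem 4.**

1. *The conclusions of Theorem 1 hold for all $\sigma$ in a dense $G_\delta$ subset of $\mathcal S$.*
2. *There is a smooth $\sigma$ satisfying* (H), *such that $\sigma''$ has exactly five zeros, all simple, and* (1.1) *has a nonconstant Lipschitz solution which is periodic with respect to a lattice of the $(t,x)$ plane. For this $\sigma$,* (1.4) *has a compactly supported solution which is not a Dirac mass.*

Thus the scalar criterion for compactness, the absence of affine pieces, is valid for (1.1) in the analytic class under (1.6) and false in the smooth class. Periodic solutions for a specially designed non-convex law were constructed by Greenberg and Rascle [GR], and our example is in their spirit. It does not disprove existence for that stress. We leave open existence for *every* smooth $\sigma$, as well as uniqueness.

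### 1.1. Structure of the paper

Section 2 puts (1.2) in characteristic form and collects the basic estimates. Section 3 constructs entropies supported in a half-plane, first from Goursat data and then from Weyl solutions. Theorems 2 and 3 are proved in Sections 4 and 5, and Theorem 1 is deduced in Section 6. Section 7 contains the proof of Theorem 4.

## 2. Preliminaries

### 2.1. Entropies in characteristic form

We always assume (1.6). Under (H) it holds because $c_0:=\min c>0$. Set

$$
s=\int_0^vc,\qquad w=u+s,\qquad z=u-s,\qquad k(s)=\frac{d}{ds}\log c^{1/2}=\frac{\sigma''}{4c^3}.
$$

Each of $(u,v)$, $(u,s)$, $(w,z)$ is a global system of coordinates on the state space. If $\sigma$ is real analytic, so is $k$.

We identify a pair $E=(\eta,q)$ with $\Psi=(A,B)$, where

$$
A=c^{1/2}\eta-c^{-1/2}q,\qquad B=c^{1/2}\eta+c^{-1/2}q .
$$

Then (1.2) becomes

$$
A_s-A_u=kB,\quad B_s+B_u=kA,\qquad\text{that is,}\qquad A_z=-\tfrac k2B,\quad B_w=\tfrac k2A. \tag{2.1}
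$$

Complex-valued solutions are allowed, and $|\Psi|=\max(|A|,|B|)$. The *datum* $\Psi_0$ of a solution is its restriction to $\{s=0\}$.

The *mirror image* of a pair is the entropy pair $(\eta,-q)(-u,v)$. This operation exchanges $A$ with $B$, and $(w,z)$ with $(-z,-w)$. Consequently (1.4) is preserved when $\nu$ is reflected by $u\mapsto-u$.

**Lemma 2.1.** *Every smooth datum determines a unique smooth solution of* (2.1), *and*

$$
|\Psi(u,s)|\le K(s)\max_{|u'-u|\le|s|}|\Psi_0(u')|,\qquad K(s):=\exp\Big|\int_0^s|k|\Big|. \tag{2.2}
$$

*Under* (H) *the following properties also hold.*

1. *$|\eta|\le C\|\Psi_0\|_\infty$ and $|q|\le Cc\,\|\Psi_0\|_\infty$, with $C$ depending only on $\sigma$.*
2. *Every tame pair satisfies, with a constant depending on the pair,*
$$|\eta_u|+|\eta_{uu}|\le C,\qquad|\eta_v|+|\eta_{uv}|\le Cc,\qquad|\eta_{vv}|\le Cc^2 .$$
3. *If $V\ge V_0$ and a real pair satisfies $|q|\le c\eta$ on the lines $\{v=\pm V\}$, then it does so on $\{|v|\ge V\}$.*

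*Proof.* The Cauchy problem is equivalent to

$$
\begin{aligned}
A(u,s)&=A(u+s,0)+\int_0^sk(r)B(u+s-r,r)\,dr,\\
B(u,s)&=B(u-s,0)+\int_0^sk(r)A(u-s+r,r)\,dr .
\end{aligned} \tag{2.3}
$$

Picard iteration and Gronwall's lemma give the first assertion.

Under (H) we have $sk(s)\ge0$ for $|v|\ge V_0$. Hence $K\le Cc^{1/2}$, which gives (1). For (2), apply (1) to $\partial_uE$ and $\partial_u^2E$, and use $\eta_v=-q_u$ and $\eta_{vv}=c^2\eta_{uu}$.

The inequality in (3) means $A,B\ge0$. If (2.3) is started from $v=\pm V$ and solved outwards, the integral terms have nonnegative kernels. The iteration therefore preserves this condition. ∎

We say that data *converge boundedly* if they are uniformly bounded and converge locally uniformly.

**Remark 2.2.** Assume (H) and $\langle\nu,c\rangle<\infty$. By Lemma 2.1 and dominated convergence, all the averages in (1.4) are continuous under bounded convergence of the data.

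Without (H), estimate (2.2) still shows that any pair agrees with a tame pair on a given compact set. So for compactly supported $\nu$, it is equivalent to require (1.4) for tame pairs or for all pairs.

### 2.2. Exponential entropies

Let $(\eta_g,q_g)$ be the pair with $\eta_g(u,0)=g(u)$ and $q_g(u,0)=0$. For $g(u)=e^{\tau u}$, $\tau\ge0$, it equals

$$
e^{\tau u}y_\tau(v)\big(1,-\rho_\tau(v)\big), \tag{2.4}
$$

where

$$
y_\tau''=\tau^2c^2y_\tau,\quad y_\tau(0)=1,\quad y_\tau'(0)=0,\qquad \rho_\tau=\frac{y_\tau'}{\tau y_\tau},\quad \rho_0=0 .
$$

The function $\rho_\tau$ vanishes at $0$, has the sign of $v$, and solves

$$
\rho'=\tau(c^2-\rho^2). \tag{2.5}
$$

**Lemma 2.3.** *Assume* (H). *Then $y_\tau(v)\ge\cosh(\tau c_0v)$, and:*

1. *for every $\bar\tau>0$ there is $V\ge V_0$ such that $|\rho_\tau(\pm V)|<c(\pm V)$ for all $\tau\in[0,\bar\tau]$;*
2. *for small $\tau>0$, the entropy $\eta_*=\cosh(\tau u)\,y_\tau(v)-1$ is convex.*

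*Proof.* The lower bound follows by comparison in the integral equation for $y_\tau$.

For (1), we argue for $v>0$, the other side being symmetric. On $[V_0,\infty)$ we have

$$
(c-\rho_\tau)'\ge-\tau(c+\rho_\tau)(c-\rho_\tau),
$$

so the inequality $\rho_\tau<c$ persists once it holds. It holds somewhere on this half-line: otherwise $\rho_\tau$ would be nonincreasing there by (2.5), while $\rho_\tau\ge c\to\infty$. Continuous dependence on $\tau$ and compactness of $[0,\bar\tau]$ give (1).

For small $\tau$ we have $|\rho_\tau|<c$ on $[-V_0,V_0]$, hence on $\mathbb R$. The Hessian of $e^{\pm\tau u}y_\tau$ is a positive multiple of $\begin{pmatrix}1&\pm\rho_\tau\\ \pm\rho_\tau&c^2\end{pmatrix}$, which proves (2). ∎

### 2.3. Compensated compactness

We use three standard results on an open subset of $\mathbb R^2$; see [Ba, Mu, T1].

- *Young measures.* Let $\mathcal E\ge0$ be continuous and tend to $+\infty$ at infinity, and let $\mathcal E(U^n)$ be bounded in $L^1_{\rm loc}$. Then a subsequence generates probability measures $\nu_{t,x}$ with $\langle\nu_{t,x},\mathcal E\rangle<\infty$ a.e. For every continuous $G=o(\mathcal E)$, we have $G(U^n)\rightharpoonup\langle\nu,G\rangle$ in $L^1_{\rm loc}$. If $\nu_{t,x}$ is a Dirac mass a.e., the subsequence converges locally in measure.
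- *Murat's lemma.* Suppose a sequence is bounded in $W^{-1,r}_{\rm loc}$ for some $r>2$, and is the sum of a sequence precompact in $H^{-1}_{\rm loc}$ and one bounded in $L^1_{\rm loc}$. Then it is precompact in $H^{-1}_{\rm loc}$.
- *The div–curl lemma.* If vector fields $X_n\rightharpoonup X$ and $X_n'\rightharpoonup X'$ in $L^2_{\rm loc}$ have divergences precompact in $H^{-1}_{\rm loc}$, then $X_n\wedge X_n'\to X\wedge X'$ in distributions.

## 3. Entropies supported in a half-plane

### 3.1. Goursat data

Entropies of the following kind go back to [Se] and [PT]. What matters here is their analytic dependence on the parameter.

**Lemma 3.1.** *For every $\xi\in\mathbb R$ there is a unique solution $\Psi^\xi=(A^\xi,B^\xi)$ of* (2.1) *with*
$$A^\xi=1\ \text{ on }\{z=0\},\qquad B^\xi=0\ \text{ on }\{w=\xi\}.$$
*It is smooth in $(\xi,w,z)$ and has the following properties.*

1. *$\eta^\xi=\frac12c^{-1/2}>0$ on $\{w=\xi\}$.*
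2. *If $k$ is real analytic and $\nu$ has compact support, then $\xi\mapsto\langle\nu,E^\xi\rangle$ is real analytic on $\mathbb R$.*
3. *The smooth solutions vanishing on some half-plane $\{w\le w_0\}$, respectively $\{w\ge w_0\}$, are exactly*
$$
\Psi_g^+=\int_{-\infty}^wg(\xi)\Psi^\xi\,d\xi,\qquad\text{respectively}\qquad \Psi_g^-=\int_w^{+\infty}g(\xi)\Psi^\xi\,d\xi,
$$
*where $g$ is smooth and vanishes for $\xi\le w_0$, respectively for $\xi\ge w_0$.*

*Proof.* In the variables $(w,z)$ the problem reads

$$
A(w,z)=1-\frac12\int_0^zk\Big(\frac{w-z'}2\Big)B(w,z')\,dz',\qquad
B(w,z)=\frac12\int_\xi^wk\Big(\frac{w'-z}2\Big)A(w',z)\,dw'.
$$

Substitute the second equation into the first and iterate. For $\xi,w,z\in[-R,R]$, the $n$-th term of the resulting series is bounded by $(C_R|z|)^n/n!$. This gives existence and uniqueness, and smoothness follows by differentiating the equations. On $\{w=\xi\}$ we have $A_z=0$, so $A=1$ there. This is (1).

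For (2), keep $z\in[-R,R]$ real, let $\xi$ and $w$ range in a convex complex neighborhood $O$ of $[-R,R]$, and integrate along segments. If $O$ is thin enough, $k$ is holomorphic and bounded on the set of all the arguments that occur. The same bound on the series applies. So $\Psi^\xi(w,z)$ is holomorphic in $\xi\in O$ and uniformly bounded. Integrate against $\nu$, with $R$ arbitrarily large.

For (3), the functions $\Psi^\pm_g$ solve (2.1), because the boundary term in $\partial_wB$ contains $B^\xi|_{w=\xi}=0$. Conversely, let $\Psi$ vanish on $\{w\le w_0\}$ and take $g=\partial_wA|_{z=0}$. Then $\Psi$ and $\Psi_g^+$ have the same $A$ on $\{z=0\}$ and the same $B$ on $\{w=w_0\}$, so they coincide. In the other case take $g=-\partial_wA|_{z=0}$. ∎

### 3.2. Weyl solutions

The function $e^{\tau u}(a(s),b(s))$ solves (2.1) if and only if

$$
a'=\tau a+kb,\qquad b'=-\tau b+ka. \tag{3.1}
$$

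Let $\mathbb H=\{\tau\in\mathbb C:\operatorname{Re}\tau>0\}$. The first part of the next lemma is classical Weyl theory, and we include its short proof.

**Lemma 3.2.** *There are holomorphic functions $m_1,m_2$ on $\mathbb H$ such that the solutions $\psi^j_\tau=(a^j_\tau,b^j_\tau)$ of* (3.1) *with*
$$\psi^1_\tau(0)=(1,m_1(\tau)),\qquad\psi^2_\tau(0)=(m_2(\tau),1)$$
*satisfy, for all $s\in\mathbb R$,*

$$
|b^1_\tau(s)|<|a^1_\tau(s)|\le K(s)e^{s\operatorname{Re}\tau},\qquad |a^2_\tau(s)|<|b^2_\tau(s)|\le K(s)e^{-s\operatorname{Re}\tau}. \tag{3.2}
$$

*In particular $|m_j|<1$. Under* (H), *$m_j(\tau/L)\to-1$ as $L\to+\infty$, for every $\tau\in\mathbb H$.*

*Proof.* Every solution of (3.1) satisfies

$$
\big(|a|^2-|b|^2\big)'=2\operatorname{Re}\tau\,\big(|a|^2+|b|^2\big). \tag{3.3}
$$

Hence the solution with $(a,b)(-R)=(1,0)$ has $|b|<|a|$ on $[-R,\infty)$. For $R>0$ the ratio $b(0)/a(0)$ is holomorphic on $\mathbb H$, bounded by $1$, and real for real $\tau$. By Montel's theorem it converges, along a sequence $R\to\infty$, to a holomorphic function $m_1$.

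The corresponding solution has $|b|\le|a|$ on all of $\mathbb R$, and the inequality is strict by (3.3). The upper bound in (3.2) follows from $a'/a=\tau+kb/a$.

To obtain $\psi^2_\tau$, apply this construction to the stress $-\sigma(-v)$, whose potential is $-k(-s)$. If $(\tilde a,\tilde b)$ is the resulting solution, set $\psi^2_\tau(s)=(\tilde b,\tilde a)(-s)$.

Now assume (H). By symmetry it suffices to treat $m_1$. For real $\tau>0$ we have $a^1_\tau>|b^1_\tau|$. Therefore

$$
\rho=-\frac q\eta=c\,\frac{a^1_\tau-b^1_\tau}{a^1_\tau+b^1_\tau},
$$

as a function of $v$, is a positive solution of (2.5) on $\mathbb R$.

Given $M>0$, choose $v_M<0$ such that $c\ge M$ on $(-\infty,v_M]$. Then $\rho(v_M)\ge M$. Indeed, otherwise $\rho'\ge\tau(M^2-\rho(v_M)^2)>0$ on $(-\infty,v_M]$, and $\rho$ could not stay positive. Since $(1/\rho)'\le\tau$, we obtain

$$
\frac1{\rho(0)}\le\frac1M+\tau|v_M| .
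$$

Thus $\rho(0)\to\infty$ as $\tau\downarrow0$, which means $m_1(\tau)\to-1$. By Vitali's theorem, the convergence of $m_1(\cdot/L)$ extends from the positive axis to $\mathbb H$. ∎

Let $g\in C_c^\infty(\mathbb R)$, $\hat g(\tau)=\int e^{-\tau u}g(u)\,du$, and let $\mu$ be bounded and holomorphic on $\mathbb H$. Define

$$
\Psi^j[g,\mu](u,s)=\frac1{2\pi i}\int_{\operatorname{Re}\tau=\gamma}\hat g(\tau)\mu(\tau)e^{\tau u}\psi^j_\tau(s)\,d\tau,\qquad\gamma>0. \tag{3.4}
$$

**Lemma 3.3.** *Formula* (3.4) *defines a tame solution of* (2.1), *independent of $\gamma$, whose datum is bounded by*
$$\frac{\|\mu\|_\infty}{2\pi}\int_{\mathbb R}|\hat g(i\omega)|\,d\omega .$$
*If $\operatorname{supp}g\subset[\xi,\infty)$, then $\Psi^1[g,\mu]$ vanishes on $\{w\le\xi\}$ and $\Psi^2[g,\mu]$ vanishes on $\{z\le\xi\}$.*

*Proof.* On $\mathbb H$ we have $|\hat g(\tau)|\le C_n(1+|\tau|)^{-n}e^{-\xi\operatorname{Re}\tau}$ for every $n$. Together with (3.1) and (3.2), this justifies differentiating under the integral and moving the line of integration. Letting $\gamma\to0$ bounds the datum and its derivatives. Letting $\gamma\to\infty$ gives the statement on the supports. ∎

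**Corollary 3.4.** *Assume* (H), *and fix one of the four families of half-planes $\{w\le\xi\}$, $\{w\ge\xi\}$, $\{z\le\xi\}$, $\{z\ge\xi\}$, $\xi\in\mathbb R$. There is a sequence of tame pairs, each vanishing on some half-plane of that family, whose data converge boundedly to the datum of the constant pair $(\eta,q)=(0,1)$.*

*Proof.* Take $g\in C_c^\infty$ with $g(0)=1$. The data of $\Psi^1[g(\cdot/L),1]$ are

$$
A(u,0)=g(u/L),\qquad B(u,0)=\frac1{2\pi i}\int_{\operatorname{Re}\tau=1}\hat g(\tau)\,m_1(\tau/L)\,e^{\tau u/L}\,d\tau .
$$

They are uniformly bounded by Lemma 3.3. By Lemma 3.2 they converge locally uniformly to $(A,B)=(1,-1)$ as $L\to\infty$. This is the datum of the constant pair $(\eta,q)=(0,-c(0)^{1/2})$, so it remains only to normalize. The other three cases follow by using $\Psi^2$ and mirror images. ∎

## 4. Structure of $\nu$

In this section $\nu$ is a compactly supported probability measure satisfying (1.4). Let $w_-$ and $w_+$ be the minimum and the maximum of $w$ on its support. Set

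$$
e^+(\xi)=\langle\nu,\mathbf 1_{w>\xi}E^\xi\rangle,\qquad e^-(\xi)=\langle\nu,\mathbf 1_{w\le\xi}E^\xi\rangle .
$$

These functions take values in $\mathbb R^2$ and are right-continuous. By Fubini's theorem, the pairs of Lemma 3.1(3) satisfy

$$
\langle\nu,E_g^\pm\rangle=\int g(\xi)e^\pm(\xi)\,d\xi. \tag{4.1}
$$

The first lemma is due to Serre [Se].

**Lemma 4.1.** *If $w_-<w_+$, there is $\Lambda\in\mathbb R$ such that the line $\ell=\mathbb R(1,\Lambda)$ contains $e^+(\xi)$ for all $\xi>w_-$ and $e^-(\xi)$ for all $\xi<w_+$.*

*Proof.* Let $g,h\in C_c^\infty$, with the support of $h$ to the left of that of $g$. Then $E_h^-\wedge E_g^+\equiv0$. By (1.4), (4.1) and right-continuity,

$$
e^-(\xi')\wedge e^+(\xi)=0\qquad\text{whenever }\xi'<\xi. \tag{4.2}
$$

By Lemma 3.1(1) and compactness, there is $\delta\in\big(0,\frac{w_+-w_-}2\big)$ such that $\eta^\xi>0$ on $\operatorname{supp}\nu\cap\{|w-\xi|\le\delta\}$ for all $\xi\in[w_-,w_+]$. Hence the first component of $e^-$ is positive on $(w_-,w_-+\delta)$, and that of $e^+$ is positive on $(w_+-\delta,w_+)$.

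By (4.2), all these nonzero vectors lie on one line $\mathbb R(1,\Lambda)$. Again by (4.2), every vector in the statement is parallel to one of them. ∎

We now remove the restrictions on $\xi$. Define the linear functional

$$
\phi(\Psi)=\langle\nu,q-\Lambda\eta\rangle .
$$

**Lemma 4.2.** *Let $k$ be real analytic and $w_-<w_+$. Then $\phi(\Psi)=0$ for every smooth solution which vanishes on a half-plane $\{w\le w_0\}$ or $\{w\ge w_0\}$, whatever the value of $w_0$.*

*Proof.* The sum $e^+(\xi)+e^-(\xi)=\langle\nu,E^\xi\rangle$ belongs to $\ell$ for $\xi\in(w_-,w_+)$. It is real analytic by Lemma 3.1(2), so it belongs to $\ell$ for all $\xi\in\mathbb R$.

For each $\xi\in\mathbb R$, at least one of the two summands belongs to $\ell$ by Lemma 4.1. Hence both do. The claim follows from (4.1) and Lemma 3.1(3). ∎

*Proof of Theorem 2.* Suppose that $\nu$ is not a Dirac mass. After reflecting it in $u$ if necessary, we have $w_-<w_+$.

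Lemma 4.2 applies to $\Psi^1[g,1]$ and to the mirror image of $\Psi^2[g,1]$, for every $g\in C_c^\infty$. On a vertical line of $\mathbb H$, the function $\tau\mapsto\phi(e^{\tau u}\psi^1_\tau)$ is bounded and continuous, and the functions $\hat g$ are dense in $L^1$. The same holds for the second family. Therefore

$$
\phi\big(e^{\tau u}(a^1_\tau,b^1_\tau)\big)=0,\qquad\phi\big(e^{-\tau u}(b^2_\tau,a^2_\tau)\big)=0\qquad\text{for all }\tau\in\mathbb H. \tag{4.3}
$$

Fix $s_0\in\mathbb R$. For $\tau\in\mathbb C$, let $P(\tau)$ and $Q(\tau)$ be the values of $\phi$ on the solutions which equal $e^{\tau u}(1,0)$ and $e^{\tau u}(0,1)$ on the line $\{s=s_0\}$. These functions are entire, because $\nu$ has compact support and the fundamental matrix of (3.1) is entire in $\tau$. Relation (4.3) reads

$$
a^1_\tau(s_0)P(\tau)+b^1_\tau(s_0)Q(\tau)=0,\qquad b^2_\tau(s_0)P(-\tau)+a^2_\tau(s_0)Q(-\tau)=0 .
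$$

By (3.2), $|P|\le|Q|$ on both open half-planes, and by continuity on all of $\mathbb C$.

The functional $\phi$ equals $1$ on the constant pair $(\eta,q)=(0,1)$, so $P(0)$ and $Q(0)$ are not both zero. Hence $Q\not\equiv0$. The quotient $P/Q$ is meromorphic and bounded, so it is constant by Liouville's theorem.

Since $s_0$ was arbitrary, the ratio $m(s)=b^1_\tau(s)/a^1_\tau(s)$ does not depend on $\tau\in\mathbb H$. On the other hand, (3.1) gives

$$
m'=-2\tau m+k(1-m^2)\qquad\text{for all }\tau\in\mathbb H .
$$

This forces $m\equiv0$ and then $k\equiv0$. So $\sigma$ is affine, contrary to the hypothesis. ∎

## 5. Boundedness of the support

In this section $\sigma$ and $\nu$ are as in Theorem 3.

**Lemma 5.1.** *There are constants $N$ and $C$ such that every bounded smooth $g$ satisfies*

$$
|\langle\nu,\eta_g\rangle|\le C\sup_{u\le N}|g(u)| .
$$

*Proof.* *Step 1.* Consider the averages $\langle\nu,E\rangle$ of the tame pairs which vanish on some half-plane $\{w\ge\xi\}$. They form a linear subspace of $\mathbb C^2$, which is necessarily closed. By Corollary 3.4 and Remark 2.2, it contains $(0,1)$. The same holds with $z$ in place of $w$.

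So there are a number $N_0$ and two tame pairs with average $(0,1)$, one vanishing on $\{w\ge N_0\}$ and the other on $\{z\ge N_0\}$. Using them as $E'$ in (1.4), we find

$$
\langle\nu,\eta\rangle=0\quad\text{for every tame pair vanishing on }\{w\le N_0\}\text{ or on }\{z\le N_0\}. \tag{5.1}
$$

*Step 2.* Let $g\in C_c^\infty((N_0,\infty))$ and $0<r<1$. By (5.1) and Lemma 3.3, the entropy of

$$
\Psi_r=\Psi^1\Big[g,\frac{1-m_2}{1-rm_1m_2}\Big]+\Psi^2\Big[g,\frac{1-m_1}{1-rm_1m_2}\Big]
$$

has zero average. Both components of the datum of $\Psi_r$ equal

$$
\frac1{2\pi i}\int_{\operatorname{Re}\tau=\gamma}\hat g(\tau)\,\frac{1-m_1m_2}{1-rm_1m_2}\,e^{\tau u}\,d\tau .
$$

Since $|m_1m_2|<1$, the fraction has modulus at most $2$ and tends to $1$ pointwise as $r\uparrow1$. Letting $\gamma\to0$ shows that these data are uniformly bounded. Taking $\gamma=1$ shows that they converge locally uniformly to $g$.

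The datum $(A,B)=(g,g)$ is that of $c(0)^{-1/2}(\eta_g,q_g)$. By Remark 2.2, $\langle\nu,\eta_g\rangle=0$.

*Step 3.* By bounded convergence, the same holds for every bounded smooth $g$ vanishing on $(-\infty,N_0+1]$. Split a general $g$ with a cutoff function equal to $1$ on this half-line and to $0$ on $[N_0+2,\infty)$. Lemma 2.1(1) then gives the claim with $N=N_0+2$. ∎

The map $g\mapsto\eta_g$ need not preserve positivity. It does so for an exponential that is flattened slowly enough. Fix a smooth $\chi:\mathbb R\to[0,1]$, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$.

**Lemma 5.2.** *Let $\bar\tau>0$ and*
$$g_L(u)=\exp\Big(\bar\tau\int_0^u\chi(u'/L)\,du'\Big).$$
*For all large $L$, we have $\eta_{g_L}\ge0$ on $\mathbb R^2$.*

*Proof.* Take $V$ from Lemma 2.3(1), and put $\tau(u)=\bar\tau\chi(u/L)\in[0,\bar\tau]$. As $L\to\infty$,

$$
\frac{g_L(u+h)}{g_L(u)}-e^{\tau(u)h}\to0,
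$$

uniformly for $u\in\mathbb R$ and $h$ in bounded sets. System (2.1) is invariant under translations in $u$. Hence (2.2) and (2.4) give

$$
\frac{(\eta_{g_L},q_{g_L})(u,v)}{g_L(u)}-y_{\tau(u)}(v)\big(1,-\rho_{\tau(u)}(v)\big)\to0,
$$

uniformly for $u\in\mathbb R$ and $|v|\le V$.

We have $y_\tau\ge1$, and the inequalities of Lemma 2.3(1) are uniformly strict on $[0,\bar\tau]$. So for large $L$ we get $\eta_{g_L}>0$ on $\{|v|\le V\}$ and $|q_{g_L}|\le c\,\eta_{g_L}$ on $\{v=\pm V\}$. Lemma 2.1(3) gives $\eta_{g_L}\ge0$ on the rest of the plane. ∎

*Proof of Theorem 3.* The function $g_L$ is bounded and equals $e^{\bar\tau u}$ for $u\le L$. By (2.2), $\eta_{g_L}\to e^{\bar\tau u}y_{\bar\tau}$ pointwise. Lemmas 2.3, 5.1 and 5.2 and Fatou's lemma yield

$$
\frac12\big\langle\nu,e^{\bar\tau(u+c_0|v|)}\big\rangle\le\big\langle\nu,e^{\bar\tau u}y_{\bar\tau}\big\rangle\le\liminf_{L\to\infty}\langle\nu,\eta_{g_L}\rangle\le Ce^{\bar\tau N}.
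$$

The constants $C$ and $N$ do not depend on $\bar\tau$. Letting $\bar\tau\to\infty$ gives $u+c_0|v|\le N$ on $\operatorname{supp}\nu$. The same argument for the reflected measure bounds $-u+c_0|v|$. ∎

## 6. Vanishing viscosity

Theorem 1 is a consequence of Theorem 2 and the next proposition. Its proof follows the $L^p$ scheme of [Sh, SS].

**Proposition 6.1.** *Let $\sigma$ be smooth and satisfy* (H). *Suppose that every compactly supported probability measure satisfying* (1.4) *is a Dirac mass. Then the conclusions of Theorem 1 hold.*

*Proof.* *Step 1: the viscous solutions.* Multiplying the last inequality in (H) by $|\sigma|$ and integrating, we obtain

$$
|\sigma|\le C(1+\Sigma)^{(1+\theta)/2}. \tag{6.1}
$$

Thus $f=o(\mathcal E)$ at infinity. Moreover $(1+\Sigma)^{(1-\theta)/2}$ is Lipschitz, so $\Sigma$ and $\sigma$ have polynomial growth.

Problem (1.3) has a local solution which belongs to every Sobolev space $H^n(\mathbb R)$, and which can be continued as long as it stays bounded. For every entropy pair,

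$$
\eta(U^\varepsilon)_t+q(U^\varepsilon)_x=\varepsilon\,\eta(U^\varepsilon)_{xx}-\varepsilon D^2\eta(U^\varepsilon)(U^\varepsilon_x,U^\varepsilon_x). \tag{6.2}
$$

Let $\eta_*$ be the convex entropy of Lemma 2.3. By (6.2), $\int\eta_*(U^\varepsilon(t))\,dx$ is nonincreasing. Since

$$
\eta_*\ge\cosh(\tau u)\cosh(\tau c_0v)-1, \tag{6.3}
$$

we have $|f|^2\le C\eta_*$. So $f(U^\varepsilon(t))$ stays bounded in $L^2$ for fixed $\varepsilon$. Duhamel's formula gives

$$
\|U^\varepsilon(t)\|_\infty\le\|U^\varepsilon(0)\|_\infty+C_\varepsilon\int_0^t(t-t')^{-3/4}\|f(U^\varepsilon(t'))\|_2\,dt',
$$

and therefore the solution is global.

Jensen's inequality and (6.2) with $\eta=\mathcal E$ give

$$
\int\mathcal E(U^\varepsilon(t))\,dx+\varepsilon\int_0^t\!\!\int\Big((u^\varepsilon_x)^2+c(v^\varepsilon)^2(v^\varepsilon_x)^2\Big)dx\,dt'\le\int\mathcal E(U_0)\,dx. \tag{6.4}
$$

*Step 2: compactness.* Pass to a subsequence generating a Young measure $\nu_{t,x}$. Since $c\le C(1+\mathcal E)^{\theta/2}$, we have $\langle\nu_{t,x},c\rangle<\infty$ a.e.

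Let $E$ be a tame pair. By Lemma 2.1(2) and (6.4), $\varepsilon\,\eta(U^\varepsilon)_x\to0$ in $L^2$, and the last term of (6.2) is bounded in $L^1$. By Lemma 2.1(1), $E(U^\varepsilon)$ is bounded in $L^{2/\theta}_{\rm loc}$, and $2/\theta>2$. Murat's lemma shows that the left side of (6.2) is precompact in $H^{-1}_{\rm loc}$.

For two tame pairs we have $|E\wedge E'|\le Cc=o(\mathcal E)$, so the div–curl lemma gives (1.4) for a.e. $(t,x)$. Choose a countable set of data in $C_c^\infty$ such that every bounded smooth datum is the limit of a boundedly convergent sequence from this set. By Remark 2.2, outside a single null set the measure $\nu_{t,x}$ satisfies (1.4) for all tame pairs.

By Theorem 3, $\nu_{t,x}$ has compact support. By hypothesis it is a Dirac mass $\delta_{U(t,x)}$. Hence, along a further subsequence, $U^\varepsilon\to U$ a.e. By (6.4), the convergence also holds in $L^p_{\rm loc}$ for $p<2$.

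*Step 3: the limit.* The energy bound follows from (6.4) and Fatou's lemma. For convex $\eta$ and $0\le\varphi\in C_c^\infty(\mathbb R^2)$, equation (6.2) gives

$$
\int_0^\infty\!\!\int\Big(\eta(U^\varepsilon)(\varphi_t+\varepsilon\varphi_{xx})+q(U^\varepsilon)\varphi_x\Big)dx\,dt+\int\eta(U^\varepsilon(0))\,\varphi(0,x)\,dx\ge0 .
$$

If $|\eta|+|q|=o(\mathcal E)$, all the integrands are equi-integrable and we can pass to the limit. This proves (1.5), including the initial term. By (6.1), the choices $\eta=\pm u$ and $\eta=\pm v$ are allowed. They show that $U$ is a weak solution with initial datum $U_0$.

If $U_0$ is bounded, then

$$
\int\eta_*(U^\varepsilon(t))\,dx\le\int\eta_*(U_0)\,dx<\infty .
$$

By (6.3), every function of $U^\varepsilon$ with polynomial growth is then locally equi-integrable. This gives the last assertion of Theorem 1. ∎

**Remark 6.2.** The compactness also holds for the physical viscosity,
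$$u_t-\sigma(v)_x=\varepsilon u_{xx},\qquad v_t=u_x .$$
Consider smooth solutions, decaying at infinity, for which $\int(\mathcal E(U)+\varepsilon^2v_x^2)\,dx$ is uniformly bounded at $t=0$. The energy identities for $(u,v)$ and for $(u-\varepsilon v_x,v)$ bound the left side of (6.4) by a constant. The entropy production is
$$\varepsilon(\eta_uu_x)_x-\varepsilon\big(\eta_{uu}u_x^2+\eta_{uv}u_xv_x\big),$$
so Step 2 applies without change.

## 7. Generic stresses and a counterexample

### 7.1. Generic stresses

We prove Theorem 4(1). Let $\mathcal R_n$ be the set of $\sigma\in\mathcal S$ for which (1.4) has a solution $\nu$ supported in $\{|u|,|v|\le n\}$ and with variance at least $1/n$. By Proposition 6.1 and Baire's theorem, it suffices to show that $\mathcal R_n$ is closed and has empty interior.

Let $\sigma_j\in\mathcal R_n$ converge to $\sigma$, and let $\nu_j$ be corresponding measures. A subsequence converges weakly to a measure $\nu$ with the same bounds on support and variance. By (2.3), the entropy pairs of $\sigma_j$ with a fixed datum converge locally uniformly to that of $\sigma$. So (1.4) passes to the limit, and $\sigma\in\mathcal R_n$.

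Now let $\sigma\in\mathcal S$ be arbitrary. Replacing it by $(1-\delta)\sigma+\delta\sigma_*$ with $\delta>0$ small, we may assume that the inequalities defining $\mathcal S$ are strict. Fix $0<\kappa<\min\sigma'$, and take nonconstant polynomials $P_j\to\sqrt{\sigma'-\kappa}$ in $C^\infty([-n-1,n+1])$. Set

$$
p_j(v)=\int_0^v(\kappa+P_j^2),\qquad \sigma_j=\sigma+\zeta\,(p_j-\sigma),
$$

where $\zeta\in C_c^\infty((-n-1,n+1))$ equals $1$ on $[-n,n]$. Then $\sigma_j\to\sigma$, and $\sigma_j\in\mathcal S$ for large $j$.

The entropy pairs of $\sigma_j$ and of $p_j$ with the same datum coincide on $\{|v|\le n\}$. Theorem 2 applies to the polynomial $p_j$, so $\sigma_j\notin\mathcal R_n$. ∎

### 7.2. Counterexample

We prove Theorem 4(2). The idea is to build the potential $k$ together with a solution of (2.1) whose second component vanishes on two parallel characteristic lines.

*The stress.* Consider the system of ordinary differential equations

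$$
a_1'=kb_1,\quad a_2'=kb_2,\quad b_1'=2b_2+ka_1,\quad b_2'=-2b_1+ka_2,\qquad k:=2b_2,
$$

with $a_1=a_2=b_1=0$ and $b_2=\delta$ at $s=0$. For small $\delta>0$ the solution exists on $[-4,4]$ and is $O(\delta)$. Moreover $k=2\delta\cos2s+O(\delta^2)$ in $C^1$. Thus $k$ has exactly four zeros in $[-\pi,\pi]$, all simple, and $k(\pm\pi)>0$.

For $s$ in a small neighborhood of $[-\pi,\pi]$, define

$$
c=\exp\Big(2\int_0^sk\Big),\qquad v=\int_0^s\frac1c,\qquad\sigma'(v)=c^2,\qquad\sigma(0)=0 .
$$

Extend $\sigma$ smoothly so that $\sigma'>0$, so that $\sigma''$ has exactly one more zero, simple and located to the left, and so that $\sigma''(v)=v$ for large $|v|$. Then (H) holds.

Direct substitution shows that

$$
\mathsf A=1+a_1(s)(1-\cos w)+a_2(s)\sin w,\qquad \mathsf B=b_1(s)(1-\cos w)+b_2(s)\sin w
$$

solve (2.1) for $|s|\le\pi$. Let $(\tilde{\mathsf A},\tilde{\mathsf B})$ be the mirror image of this solution. On the square $0\le w,z\le2\pi$ we have

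$$
\mathsf B=0\ \text{ for }w\in\{0,2\pi\},\qquad\tilde{\mathsf A}=0\ \text{ for }z\in\{0,2\pi\}. \tag{7.1}
$$

*The solution.* Let $h(y)=\operatorname{dist}(y,4\pi\mathbb Z)$. For $(y_1,y_2)\in\mathbb R^2$, put $w=h(y_1)$, $z=h(y_2)$ and $\epsilon_i=h'(y_i)=\pm1$. Define

$$
F=\mathsf A-\epsilon_1\epsilon_2\tilde{\mathsf A},\qquad G=\tilde{\mathsf B}-\epsilon_1\epsilon_2\mathsf B .
$$

For any two solutions of (2.1), the form $AA'\,dw-BB'\,dz$ is closed. Apply this with $(A',B')=\epsilon_1(\mathsf A,\mathsf B)-\epsilon_2(\tilde{\mathsf A},\tilde{\mathsf B})$. It follows that, for every entropy pair $E$, the form

$$
\omega_E=AF\,dy_1+BG\,dy_2
$$

is closed on each square where $\epsilon_1$ and $\epsilon_2$ are constant. By (7.1), its tangential component is continuous across the sides of these squares. Hence $\omega_E$ is the differential of a Lipschitz function on $\mathbb R^2$.

The constant pairs $(1,0)$ and $(0,-1)$ define in this way two Lipschitz functions $x$ and $t$, with

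$$
dx=c^{1/2}(F\,dy_1+G\,dy_2),\qquad dt=c^{-1/2}(F\,dy_1-G\,dy_2).
$$

Since $F,G,c=1+O(\delta)$, the map $y\mapsto(t,x)$ differs from an invertible linear map by a map with small Lipschitz constant. It is therefore a bi-Lipschitz homeomorphism of $\mathbb R^2$. The state $U$ with coordinates $(w,z)$ becomes a nonconstant Lipschitz function of $(t,x)$.

For every pair we have $\eta\,dx-q\,dt=\omega_E$, so $\eta(U)_t+q(U)_x=0$. In particular $U$ solves (1.1). The forms $dt$ and $dx$ are $4\pi$-periodic in $y_1$ and $y_2$, so $U$ is periodic with respect to a lattice of the $(t,x)$ plane.

Finally, the solutions $U(nt,nx)$ conserve all entropies. They generate a Young measure independent of $(t,x)$, whose support is the whole square $0\le w,z\le2\pi$. By the div–curl lemma, this measure satisfies (1.4). ∎
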